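# Online Service with Delay: Logarithmic in the Depth on Trees, Not Constant in General

Claude

*Autonomous unpublished manuscript*

## Abstract

In online service with delay, a server travels through an $n$-point metric space to serve requests, paying for its movement and for the time that requests wait. Azar, Ganesh, Ge, and Panigrahi derived a poly-logarithmic competitive ratio from an $O(h^3)$-competitive algorithm for hierarchically separated trees (HSTs) of depth $h$. They asked whether a constant ratio is possible. The best general bound since then is Touitou's $O(\log n)$.

We give a randomized $O(\log h)$-competitive algorithm for every tree of depth $h$. It yields ratio $O(\log\log n)$ on HSTs, and also for multi-level aggregation on arbitrary trees. We then answer the question in the negative: on general metrics, every randomized algorithm has ratio $\Omega(\sqrt{\log n})$. The upper bound for general metrics remains $O(\log n)$.

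## 1 Introduction

Requests arrive over time at points of a metric space, and a single server must visit each of them after its arrival. Every request announces a penalty that grows while it waits. The objective is the length of the server's route plus the total penalty. This is the *online service with delay* (OSD) problem of Azar, Ganesh, Ge, and Panigrahi [2].

Their main theorem is a ratio of $O(\log^4 n)$. It is a corollary of an $O(h^3)$ bound on HSTs of depth $h$. Azar and Touitou [4] improved the tree algorithm and obtained $O(\log^2 n)$. Touitou [17] then reached $O(\log n)$ deterministically, without trees. To our knowledge, all earlier bounds in terms of $h$ are at least linear, and no super-constant lower bound was known.

Our first result improves the tree theorem exponentially and does not require the tree to be an HST.

**Theorem 1.** *On every edge-weighted tree of depth $h\ge2$, there is a randomized algorithm for OSD with competitive ratio $O(\log h)$.*

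The example below shows why depth is an obstacle. Algorithms for OSD look ahead: on crossing an edge, they also serve requests beyond it that will soon be urgent. Take a path $e_1,\dots,e_h$ leaving the server, with many short leaves at the far end of each $e_k$. At each integer time, one leaf at $e_k$ receives a request due $k$ units later.

An offline solution crosses $e_k$ about once every $k$ units, so it is natural to look $k$ units ahead at $e_k$. Now suppose that the algorithm sets out at times $t$ and $t+2$. After time $t$, the first remaining deadline beyond $e_k$ is $t+k$. At time $t+2$, edge $e_{k-1}$ looks ahead to $t+k+1$, so $e_k$ is crossed again. The whole path is paid for, and the look-ahead has advanced by only two units. Our algorithm limits this creeping by choosing each look-ahead at random.

**HSTs.** An HST with $n$ leaves, in which each edge is half as long as its parent, embeds with constant distortion into a tree of depth $O(\log n)$ [6, Theorem 8]. Theorem 1 therefore gives ratio $O(\log\log n)$ on these metrics, where the previous bound was $O(\log n)$.

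**General metrics.** The main open question of [2] is whether OSD has a constant competitive ratio. It does not.

**Theorem 2.** *For every $n$, there is an $n$-point metric on which every randomized algorithm for OSD has competitive ratio $\Omega(\sqrt{\log n})$. This holds on series-parallel graphs, with deadlines as the only penalties, and with an additive constant allowed.*

We do not improve the upper bound for arbitrary metrics. Combined with the embedding of [10], Theorem 1 gives $O(\log n\log\log n)$, which beats [2, 4] but not [17]. On general metrics, our advance is the lower bound.

**Multi-level aggregation.** In this problem, a service is a subtree containing the root, and its cost is its weight. The best previous bounds were $O(h)$ [1] and $O(\log n)$ [5].

**Theorem 3.** *On every tree with $n$ vertices and depth $h\ge2$, there is a randomized algorithm for multi-level aggregation with delay whose competitive ratio is $O(\log\min\{h,\,1+\log n\})$.*

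**Model.** An input is a finite list of requests. A request $r$ is released at time $a_r$, together with its penalty function. Penalty functions take values in $[0,\infty]$, start at zero, are non-decreasing and left-continuous, and tend to infinity. A deadline is a penalty that jumps from $0$ to $\infty$. Moves take no time. The metric is known in advance, and the adversary is oblivious.

**Open Problems.** The ratio on general metrics now lies between $\sqrt{\log n}$ and $\log n$, and a constant ratio on trees remains possible. Our algorithms are obtained through a minimax argument and have no running-time guarantee. Efficient or deterministic versions would be of interest.

Section 2 describes the algorithm, and Section 3 bounds its competitive ratio. Section 4 treats multi-level aggregation. Section 5 proves the lower bound.

### 1.1 Our Techniques

**A known distribution.** By the minimax principle [18], it suffices to handle an input drawn from a known distribution. The algorithm can then compute conditional probabilities of statements about the offline solution. Kesselheim, Molinaro, Patton, and Singla [12] developed this viewpoint for fractional online problems.

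**Random horizons.** We keep the recursive time forwarding of [2], but use no budgets. Each crossed edge looks ahead to a random quantile of the time of its next offline visit. The quantile is chosen geometrically from $O(\log h)$ values. When a look-ahead passes an earlier one, it therefore tends to pass it by an interval of probability $\Omega(1/\log h)$. We show that the corresponding events are nearly disjoint. The resulting guarantee holds separately for every edge.

**Parallel routes.** For the lower bound, we place many slightly longer routes alongside an edge. The algorithm must repeatedly choose between a cheap detour that may prove useless and the risk of a separate trip later. Recursing $L$ times adds $\Omega(L)$ to the ratio and uses $2^{O(L^2)}$ vertices.

### 1.2 Related Work

**Service and aggregation on trees.** Bienkowski, Kraska, and Schmidt [8] studied OSD on a line. For multi-level aggregation, Bienkowski et al. [7] gave the first bounds depending only on the depth. Linear bounds are known for deadlines [9, 14] and for delays [1]. Lin and Turoczy [13] obtained a bound for deadlines that is linear in the caterpillar dimension. Our Lemma 5 adapts the top-down offline construction of nested hitting sets in [7].

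**Lower bounds with deadlines.** Azar, Chiplunkar, Kutten, and Touitou [3] proved an $\Omega(\sqrt{\log n})$ bound for set cover with delay, which Touitou [16] strengthened. These bounds transfer to node-weighted and directed Steiner problems [5, 16], but those reductions do not produce metrics. We borrow from [3] the idea of recursively offering a slightly more expensive way to serve extra requests. Our graphs are variants of the diamond graphs of Imase and Waxman [11].

## 2 Random Horizon Algorithm

We describe the algorithm for a known input distribution with finite support. Lemma 11 will remove this assumption. Each input in the support comes with a fixed solution of finite cost, called OPT.

There are finitely many times at which, for some input in the support, a request is released or OPT moves. We number them $1,\dots,N$ and call them *steps*. The algorithm acts only at steps. Let $o_t$ be OPT's position at the end of step $t$.

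We write $\Pr_t$ for probability conditioned on the requests released by step $t$ and on the algorithm's random choices through step $t$. These choices are independent of the input. Hence the algorithm can evaluate $\Pr_t$ of any event determined by the input at the start of step $t$.

Each edge gives two *arcs*, one in each direction. For an arc $e$, let $H_e$ be the side of the tree into which it points. Write $b\succeq e$ if $H_b\supseteq H_e$, that is, if some directed path begins with $b$ and ends with $e$. A directed path has at most $2h$ arcs. Put
$$K=\lceil\log_2h\rceil+11,\qquad \delta=\frac1{16K},\qquad g_j=\frac12-\frac{j}{4K}\quad(1\le j\le K).$$

### 2.1 The Home

Between steps, the server rests at a vertex called the *home*, initially its starting vertex. In step $t$, as long as some arc $e$ leaving the home has $\Pr_t[o_t\in H_e]>3/4$, the home moves across $e$. It cannot backtrack within a step. Let $Z_t$ be the path it follows, including both endpoints.

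*An arc $e$ is **outward** in step $t$ if $Z_t$ does not meet $H_e$.*

The outward arcs form a forest hanging from $Z_t$. Every outward arc satisfies $\Pr_t[o_t\in H_e]\le3/4$, since $H_e$ lies beyond an arc leaving the final position of the home.

**Lemma 4.** *In expectation, the home crosses each edge at most twice as often as OPT does.*

*Proof.* Let $\Phi$ be the indicator that the edge separates the home from OPT. Initially $\Phi=0$. In each step, move OPT first. Each of its crossings raises $\Phi$ by at most 1. A crossing by the home lowers $\Phi$ by at least $3/4-1/4$ in conditional expectation. The claim follows because $\Phi\ge0$. ∎

### 2.2 Windows and Visits

Let $\pi_r$ be the step in which OPT serves request $r$.

*The **window** of $r$ is $[a_r,\tau_r]$, where $\tau_r$ is the first step $t\ge a_r$ with $\Pr_t[\pi_r\le t]\ge7/8$.*

The algorithm recognizes the end of a window when it arrives, but may not know it in advance. It works with the following estimate.

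*The **due date** $d_r(t)$ is the largest $\theta$ such that $\Pr_u[\tau_r\ge\theta]\ge\delta$ for some $u\in[a_r,t]$.*

Due dates never decrease and are at most $N$. They satisfy
$$\Pr\nolimits_t[\tau_r>d_r(t)]<\delta. \tag{1}$$

Next we choose, for each input, nested sets of steps that meet all the windows. The elements of $P_e$ below are called the *visits* of $e$.

**Lemma 5.** *For every input, there are sets $P_e\subseteq\{1,\dots,N\}$ with the following properties.*

- *(V1) $P_e$ contains every step in which $e$ is not outward.*
- *(V2) If $b\succeq e$, then $P_b\supseteq P_e$.*
- *(V3) $P_e$ meets the window of every request in $H_e$.*
- *(V4) If $e$ is outward in step $t\in P_e$, then the window of some request in $H_e$ meets $P_e$ only in $t$.*

*Proof.* Process the arcs in order of decreasing $|H_e|$. Let $x$ be the tail of $e$. Let $A$ be the intersection of $P_b$ over the arcs $b\succeq e$ with head $x$, or the set of all steps if there is no such arc. By (V1) for those arcs, $A$ contains every step $t$ in which $Z_t$ meets $H_e\cup\{x\}$.

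We claim that $A$ meets the window $W$ of every request in $H_e$. This is clear if $Z_t$ meets $H_e\cup\{x\}$ for some $t\in W$. Otherwise, throughout $W$ the home stays in one branch at $x$ other than $H_e$. Let $b$ be the arc from that branch into $x$. Then $P_b$ meets $W$ by (V3), and every other set in the intersection contains $W$ by (V1). This proves the claim.

Take $P_e$ to be an inclusion-minimal subset of $A$ satisfying (V1) and (V3). Then (V2) holds by construction, and (V4) holds by minimality. ∎

Fix these sets for every input in the support. Let $\rho_e(t)$ be the first visit of $e$ strictly after $t$, or $N+1$ if there is none.

### 2.3 Serving Requests

In step $t$, the algorithm moves the home and then examines the outward arcs from the top down. An arc $e$ is examined if its tail lies on $Z_t$ or its parent arc has been traversed. It is handled as follows.

1. Its **inherited horizon** $\bar\theta_e$ is $t+1$ if its tail lies on $Z_t$. Otherwise, $\bar\theta_e$ is the horizon of its parent.
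2. The arc is **traversed** if some pending request $r$ in $H_e$ has $d_r(t)<\bar\theta_e$. We fix one such request as the **witness** of this traversal.
3. If $e$ is traversed, draw an independent $J\in\{1,\dots,K\}$ with $\Pr[J\ge j]=2^{1-j}$. Set
$$\eta_e=\max\{\theta:\Pr\nolimits_t[\rho_e(t)\ge\theta]\ge g_J\}.$$
The **horizon** of $e$ is $\theta_e=\max\{\bar\theta_e,\eta_e\}$.

The server then walks along $Z_t$ and makes depth-first detours over the traversed arcs. It serves every request it meets and finishes at the new home.

**Lemma 6.**

*(a) After step $t$, every pending request has due date greater than $t$. If $e$ was traversed in step $t$, every pending request in $H_e$ has due date at least $\theta_e$.*

*(b) If $e$ is traversed in step $t$, then $\Pr_t[\rho_e(t)\ge\bar\theta_e]\ge1/4$ and $\Pr_t[\rho_e(t)\le\theta_e]\ge1/2$.*

*Proof.* Suppose that $r$ remains pending, and let $f$ be the first untraversed arc on the path from $Z_t$ to $r$. Then $d_r(t)\ge\bar\theta_f$. This value is at least $t+1$ and at least every earlier horizon on the path, which proves (a).

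For (b), $\bar\theta_e$ equals either $t+1$ or $\eta_b$ for some $b\succeq e$. The first bound is trivial in the former case. In the latter, it follows from (V2) and $g_J\ge1/4$. The second bound holds because $\Pr_t[\rho_e(t)>\eta_e]<g_J\le1/2$. ∎

In particular, every request is served by step $N$.

## 3 Competitive Ratio of the Random Horizon Algorithm

We begin with the penalties.

**Lemma 7.** *The algorithm's expected penalty is at most $128K$ times that of OPT.*

*Proof.* Condition on the history through the release of $r$, which fixes its penalty function. Let $\theta>a_r$.

If the algorithm serves $r$ in step $\theta$ or later, then $d_r(\theta-1)\ge\theta$ by Lemma 6(a). So the martingale $u\mapsto\Pr_u[\tau_r\ge\theta]$ has reached $\delta$. By Doob's maximal inequality, this has probability at most $\Pr[\tau_r\ge\theta]/\delta$.

The event $\tau_r\ge\theta$ is determined by step $\theta-1$, and on it $\Pr_{\theta-1}[\pi_r\ge\theta]>1/8$. Hence $\Pr[\tau_r\ge\theta]\le8\Pr[\pi_r\ge\theta]$.

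Each tail probability of the algorithm's service step is therefore at most $8/\delta=128K$ times that of $\pi_r$. Since the penalty is non-decreasing, the lemma follows. ∎

For the movement, we repeatedly use the following consequence of conditioning. Suppose that certain steps are selected online, and each comes with an event of conditional probability at least $p$. Then the expected number of these events that occur is at least $p$ times the expected number of selected steps. The same holds with "at most" in both places.

*The **tick** $\kappa_e(s)$ is the first step $t>s$ in which either $e$ is not outward, or some request in $H_e$ released after $s$ has $\tau_r=t$. If there is no such step, it is $N+1$.*

A tick is recognized when it occurs. Moreover,
$$\rho_e(s)\le\kappa_e(s)\qquad\text{and}\qquad |P_e\cap(s,\kappa_e(s))|\le2. \tag{2}$$
The first inequality follows from (V1) and (V3). For the second, suppose that the interval contains three visits. By (V4), the window of some request in $H_e$ lies strictly between the outer two, contradicting the definition of the tick.

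*Let $\Gamma$ be the largest conditional expected number of traversals of an arc $e$ in $[s,\kappa_e(s))$. The maximum is over all $e$, all $s$, and all histories through step $s$ in which $e$ is traversed in step $s$.*

Clearly $\Gamma\le N$. The movement cost is controlled by $\Gamma$.

**Lemma 8.** *If OPT crosses the edge of an arc $e$ an expected $X$ times, then $e$ is traversed at most $13\Gamma X$ times in expectation.*

*Proof.* Divide the traversals into phases. A phase begins with a traversal in some step $s$ and covers $[s,\kappa)$, where $\kappa=\kappa_e(s)$. The next traversal begins the next phase. Each phase has at most $\Gamma$ traversals in conditional expectation, so it suffices to count phases. There are three kinds.

**Case 1.** *$\kappa\le N$, and $e$ is not outward in step $\kappa$.* The home crosses the edge in that step. By Lemma 4, there are at most $2X$ such phases in expectation.

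**Case 2.** *$\kappa\le N$, and $e$ is outward in step $\kappa$.* Some request $r$ in $H_e$, released after $s$, has $\tau_r=\kappa$. Thus
$$\Pr\nolimits_\kappa[\pi_r\le\kappa\text{ and }o_\kappa\notin H_e]\ge7/8-3/4=1/8.$$
On this event, OPT crosses the edge during $(s,\kappa]$. These intervals are disjoint for different phases, so this case contributes at most $8X$.

**Case 3.** *$\kappa=N+1$.* There is at most one such phase. If it exists, then OPT is in $H_e$ at some time, and the home is outside $H_e$ at some time. They start together, so one of them crosses the edge. This case contributes at most $3X$. ∎

We now analyze how horizons creep forward. Suppose that an arc $v$ is traversed in step $t_0$ and receives horizon $\phi_0$. We maintain a mark $\phi$, initially $\phi_0$, through the steps $t$ with $t_0<t<\phi_0$.

*If in such a step some traversed arc $b\succeq v$ draws $\eta_b>\phi$, we take the one nearest the home and raise $\phi$ to its value $\eta_b$. This is a **push**.*

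Let the $i$th push occur in step $t_i$ at arc $b_i$, raising the mark to $\phi_i$. Put $b_0=v$. For $i\ge1$, the inherited horizon of $b_i$ in step $t_i$ is at most $\phi_{i-1}$. By Lemma 6(a), for every $i\ge0$,
$$\text{requests in $H_{b_i}$ that are pending after step $t_i$ have due date at least $\phi_i$.} \tag{3}$$

**Lemma 9.** *Conditioned on the history through step $t_0$, the expected number $M$ of pushes is at most $16K+2^{5-K}h\Gamma$.*

*Proof.* Reveal the draws of each step from the top down. Consider a draw by an arc $b\succeq v$ in a step $t\in(t_0,\phi_0)$ that has had no push so far. It causes a push exactly when
$$g_J\le\Pr\nolimits_t[\rho_b(t)>\phi].$$
Call the draw a *trial* if the right side is at least $g_K=1/4$. For a trial, let $j$ be the least index for which $g_j$ is at most the right side. A push occurs exactly when $J\ge j$.

Call the push *marginal* if $j=K$, and *long* if $J>j$. Let $M_0$ be the expected number of marginal pushes. When $j<K$, a push is long with probability $1/2$. The expected number of long pushes is therefore $(M-M_0)/2$.

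**Marginal pushes.** Fix $m\le2h$, and consider only trials at arcs $b$ whose directed path to $v$ has $m$ arcs, counting both ends. Group these trials into rounds. A round starts with a trial at some arc $b$ in step $t$ and covers $[t,\kappa_b(t))$.

Throughout the round, $b$ is outward, so it is the only outward arc at position $m$. The round thus contains at most $\Gamma$ trials in conditional expectation. By (2) and the definition of a trial, $\Pr_t[\kappa_b(t)>\phi_0]\ge1/4$, and on this event the round is the last one. Hence there are at most 4 rounds in expectation.

Summing over $m$ gives at most $8h\Gamma$ trials in expectation. Each causes a marginal push with probability at most $2^{1-K}$, so
$$M_0\le2^{4-K}h\Gamma. \tag{4}$$

**Long pushes.** For each push $i$, define the event
$$E_i=\{\phi_{i-1}<\rho_{b_i}(t_i)\le\phi_i\}.$$
The definition of $\eta$ gives $\Pr_{t_i}[\rho_{b_i}(t_i)>\phi_i]<g_J$. For a long push, it follows that
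$$\Pr\nolimits_{t_i}[E_i]\ge g_j-g_J\ge\frac1{4K}. \tag{5}$$

Call push $k$ a *descent* if $b_k\preceq b_{k-1}$. Let $r_k$ be the witness for $b_k$ in step $t_k$. Its due date is less than $\phi_{k-1}$. For a descent, (3) therefore shows that $r_k$ was released after $t_{k-1}$. Define $Q_k=\{\tau_{r_k}\ge\phi_{k-1}\}$. By (1), $\Pr_{t_k}[Q_k]<\delta$.

*Claim. If $i<l$ and both $E_i$ and $E_l$ occur, then $Q_k$ occurs for some descent $k\in(i,l]$.*

By $E_i$, the arc $b_i$ has no visit in $(t_i,\phi_{i-1}]$. This interval contains $t_{i+1},\dots,t_l$. By (V1), $b_i$ is outward in all these steps, so it lies on the path from the home to $v$. Consequently each of $b_i,\dots,b_l$ is either $\succeq b_i$ or on the path from $b_i$ to $v$.

Again by $E_i$, the arc $b_i$ has a visit in $(\phi_{i-1},\phi_i]\subseteq(t_l,\phi_{l-1}]$. This is a real visit, because $\phi_i<\phi_l\le N+1$. By $E_l$, the arc $b_l$ has no visit in $(t_l,\phi_{l-1}]$. Thus (V2) rules out $b_l\succeq b_i$, and we have $b_l\prec b_i$.

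Let $k$ be the first index in $(i,l]$ with $b_k\preceq b_l$. Then $b_{k-1}\succ b_l\succeq b_k$, so $k$ is a descent, and $r_k$ lies in $H_{b_l}$. Suppose that $Q_k$ fails. Then the window of $r_k$ lies in $(t_i,\phi_{l-1})$, and by (V3) it contains a visit $u$ of $b_l$. If $u>t_l$, this contradicts $E_l$. If $u\le t_l$, then $u$ is also a visit of $b_i$ by (V2), which contradicts $E_i$. The claim follows.

Apply the claim to consecutive indices whose events $E_i$ occur. The descents obtained are distinct, so in every outcome
$$\sum_i\mathbf 1[E_i]\le1+\sum_{\text{descents }k}\mathbf 1[Q_k].$$
Taking expectations and using (5), we get
$$\frac{M-M_0}{8K}\le1+\delta M=1+\frac{M}{16K}.$$
Hence $M\le16K+2M_0$, and (4) completes the proof. ∎

**Lemma 10 (Main Lemma).** $\Gamma\le56(1+16K)$.

*Proof.* Fix an arc $v$ and a history in which $v$ is traversed in step $s$. Let $s=s_0<s_1<\cdots$ be its traversals before $\kappa=\kappa_v(s)$. For $i\ge1$, call traversal $s_i$ *fresh* if its witness was released after $s_{i-1}$.

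Consider a fresh traversal with witness $r$. By Lemma 6(b) and (1), with conditional probability at least $1/4-\delta\ge3/16$, we have
$$\tau_r\le d_r(s_i)<\bar\theta_v\le\rho_v(s_i).$$
On this event, the visit that (V3) provides in the window of $r$ lies in $(s_{i-1},s_i]$. By (2), at most two of these intervals contain a visit. So the expected number of fresh traversals is at most $32/3<11$.

Now divide the traversals into epochs, the first of which starts at $s$. Suppose that an epoch starts in step $t_0$ with horizon $\phi_0$. The next epoch starts at the first later traversal that is fresh or occurs in a step at least $\phi_0$.

**The number of epochs.** By Lemma 6(b), an epoch has $\rho_v(t_0)\le\phi_0$ with conditional probability at least $1/2$. When this happens, one of the following holds:

- The epoch is the last one.
- The next epoch starts with a fresh traversal.
- The next epoch starts in a step $t'\ge\phi_0$, and $(t_0,t']$ contains a visit of $v$.

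By (2), the third alternative occurs at most twice. The expected number of epochs is therefore at most $2(1+11+2)=28$.

**The length of an epoch.** Consider the pushes defined from $t_0$. We show by induction that every later traversal $s_i$ in the epoch coincides with a push.

Its witness was released by step $s_{i-1}$, which is either $t_0$ or the step of a push. So the witness was pending after the most recent push, or after $t_0$ if there has been none. By (3), its due date is at least the current mark $\phi$. Hence $\bar\theta_v>\phi\ge s_i+1$. Some arc above $v$ must then have drawn a value exceeding $\phi$, and a push occurs.

By Lemma 9, an epoch has at most $1+16K+2^{5-K}h\Gamma$ traversals in conditional expectation. Maximizing over $v$, $s$, and the history gives
$$\Gamma\le28\,(1+16K+2^{5-K}h\Gamma)\le28(1+16K)+\Gamma/2.$$
Since $\Gamma$ is finite, the lemma follows. ∎

It remains to remove the known distribution. This is the standard minimax argument, with compactness used to handle continuous time.

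**Lemma 11.** *Suppose that for every finitely supported distribution, with an optimal solution fixed for each input, some online algorithm acting only at steps has expected cost at most $c$ times the expected optimum. Then there is a $c$-competitive randomized algorithm.*

*Proof.* We may describe a solution by an order of the requests and non-decreasing service times $t_r\in[a_r,\infty]$, with the server moving directly between consecutive requests. For each input $\sigma$, these descriptions form a compact space $S_\sigma$. The cost is lower semicontinuous on it, so the optimum is attained.

A deterministic online algorithm is a point of $\prod_\sigma S_\sigma$ satisfying the following condition: if two inputs agree before a time $t$, so do their solutions. This condition is closed, because a service that is strictly before $t$ in a limit is eventually strictly before $t$. Thus these algorithms form a compact space. The Radon probability measures on it are compact in the weak-* topology. For each $\sigma$, the measures whose expected cost on $\sigma$ is at most $c$ times its optimum form a closed set. It suffices to show that finitely many of these sets always intersect.

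Fix a finite set $\Sigma$ of inputs. There are finitely many deterministic online strategies on $\Sigma$ that act only at steps and have finite cost on every input of $\Sigma$. By hypothesis, for each distribution with full support on $\Sigma$, one of them has expected cost at most $c$ times the expected optimum. By continuity, this holds for every distribution on $\Sigma$. Von Neumann's minimax theorem gives a mixture that is $c$-competitive on every input of $\Sigma$. Extend each strategy to all inputs by serving everything immediately once the history is inconsistent with $\Sigma$. ∎

*Proof of Theorem 1.* Consider an edge that OPT crosses an expected $X$ times. The edge has two arcs, and each traversal costs two crossings. By Lemmas 4, 8, and 10, the server crosses it at most $(2+52\Gamma)X=O(K)X$ times in expectation. Lemma 7 bounds the penalties. The algorithm therefore has ratio $O(K)=O(\log h)$ for every finitely supported distribution, and Lemma 11 finishes the proof. ∎

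## 4 Multi-Level Aggregation

Sections 2 and 3 compare the algorithm with any fixed solution of finite cost. This lets us treat a server that must return to the root.

*Proof of Theorem 3.* Let OPT be an optimal aggregation schedule, with each service carried out as a closed depth-first tour. Then $o_t$ is always the root, so the home never moves. In each step, our algorithm tours a rooted subtree, which we output as a service. This gives ratio $O(\log h)$ for a known distribution.

The proof of Lemma 11 applies with a solution described by its service times alone. The cost is still lower semicontinuous, since merging services cannot increase their total weight.

It remains to reduce the depth to $O(\log n)$. Partition the edges into heavy paths [15], so that every path from the root meets at most $1+\log_2n$ of them. Let $Q$ be a heavy path with top vertex $x$. For each integer $i$, merge the vertices of $Q$ whose distance from $x$ lies in $(2^{i-1},2^i]$ into one node. Join this node to the node containing $x$ by an edge of length $2^i$. The new tree has depth at most $1+\log_2n$.

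Take any set of requests, and suppose that its spanning subtree uses a prefix of $Q$ of length $y>0$. In the new tree, the edges used for $Q$ have lengths that are distinct powers of two, the largest lying in $[y,2y)$. Their total is between $y$ and $4y$. Thus all service costs are preserved within a factor of 4. ∎

## 5 General Metrics

Fix an integer $L\ge2$, and put $U=L2^L$ and $T=8U$. We first analyze a game without a metric, and then embed it recursively in a graph.

### 5.1 A Game with Items

There are $T$ items and $T$ disjoint time intervals called *slots*. Items are requested over time, with deadlines. A request is satisfied by visiting its item between the request and the deadline. An online player learns of each slot when it starts. The player pays $1/L$ for a visit during a slot and $1$ for any other visit.

**Lemma 12.** *There is a finitely supported distribution over slot times and requests with the following properties.*

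*(a) In every outcome, there is a bijection from items to slots such that visiting each item at any time in its slot satisfies all requests.*

*(b) Every online player that satisfies all requests pays at least $T/32$ in expectation.*

*Proof.* Group the first $7U$ slots into $U$ *units* of seven slots each. *Boundary* $u$ is the end of unit $u$, and its *height* is the exponent of 2 in $u$. For $0\le j<L$, there are $U/2^{j+1}$ boundaries of height $j$. Split them into groups of $L$ consecutive ones. In each group, independently choose one uniformly random boundary to be a *stop*.

For $0\le j<L$, split the units into consecutive *$j$-blocks* of $2^j$ units. Level $j$ has a current *batch* of $2^j$ items, all of which are requested at the start of every $j$-block. A stop of height at least $j$ retires this batch and replaces it with unused items. We verify below that $T$ items suffice.

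**Times and deadlines.** Put $B=2T$, and start a clock at 0. A slot that comes up at clock value $c$ occupies $[c+1/3,c+2/3]$ and advances the clock to $c+1$. A stop of height $j$ advances the clock to the next multiple of $B^{j+1}$. Requests of level $j$ are issued at the clock value at which their block begins. Their deadline is the next multiple of $B^{j+1}$.

There are fewer than $B$ slots and stops in total. Each slot, and each stop of height less than $j$, adds at most $B^j$ to the clock. So the clock reaches a deadline of level $j$ only through a stop of height at least $j$.

All requests for a batch therefore have the same deadline. For a retired batch, it falls between the slots on either side of the retiring stop. For any other batch, it falls after all $T$ slots. All times are at most $B^{L+1}$, and the requests reveal nothing about future stops.

**Proof of (a).** A retired batch of level $i$ needs $2^i$ slots in its last $i$-block. Blocks form a laminar family. We can therefore meet these demands from the smallest blocks upward, provided that every block has enough slots for all demands inside it.

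Consider a $j$-block. A stop at its right end creates demand less than $2^{j+1}$ inside it. For $i<j$, its interior has $2^{j-i-1}$ boundaries of height $i$. At most $2^{j-i-1}/L+2$ of these are stops, and each creates demand less than $2^{i+1}$. The total is at most
$$2^{j+1}+\sum_{i<j}\left(\frac{2^j}{L}+2^{i+2}\right)\le7\cdot2^j,$$
which is the number of slots in the block.

Thus the retired batches fit in the first $7U$ slots. The final batches contain fewer than $2^L\le U$ items and fit in the last $U$ slots. In particular, $T$ items suffice. Assign the unused items to the remaining slots arbitrarily.

**Proof of (b).** Let $u$ be a boundary of height $j<L$. Call it *open* if no earlier boundary in its group is a stop. Consider the $j$-block ending at $u$. Let $Y$ be the number of items in its level-$j$ batch that the player visits during the slots of this block.

Condition on everything through the last of these slots. If $u$ is open, it is a stop with probability at least $1/L$. In that case, the other $2^j-Y$ items must be visited outside slots, between the start of the block and the deadline. So an open boundary costs at least
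$$Y/L+(2^j-Y)/L=2^j/L$$
in expectation.

No visit is counted twice. Different levels use different items, and different boundaries of the same height use disjoint periods. In expectation, at least half of each group is open. The total expected cost is therefore at least
$$\sum_{j=0}^{L-1}\frac12\cdot\frac{U}{2^{j+1}}\cdot\frac{2^j}{L}=\frac U4=\frac T{32}.$$
This proves (b). ∎

### 5.2 The Recursive Instance

Let $G_0$ be a single edge $pq$ of length 1, created at stage 0. The server starts at $p$.

To obtain $G_i$, keep all of $G_{i-1}$. For each edge $e$ created at stage $i-1$ and each item $y$, add a vertex $m_{e,y}$. Join it to both ends of $e$ by edges of length $(1+1/L)\ell(e)/2$, where $\ell(e)$ is the length of $e$. These graphs are series-parallel, and distances between old vertices do not change. The edges created at stage $i$ have total length
$$W_i=T^i(1+1/L)^i.$$

We define a random input $I_i$ on $G_i$. Call a request *immediate* if its deadline equals its release time. The input $I_0$ consists of immediate requests at $p$, $q$, and $p$, at three successive times.

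The input $I_i$ begins and ends with an immediate request at $p$. Strictly between them, it runs the game of Lemma 12, interpreted as follows:

- A request for item $y$ becomes a request at $m_{e,y}$, with the same deadline, for every edge $e$ of stage $i-1$.
- Each slot contains an independent copy of $I_{i-1}$, rescaled in time to fill the slot.

**Lemma 13.** *Every outcome of $I_i$ has a solution that starts and ends at $p$, crosses each edge of stage $i$ exactly twice, and crosses no other edge.*

*Proof.* This is clear for $i=0$. For $i\ge1$, use the bijection of Lemma 12(a). In the slot of item $y$, follow the inductive solution for that copy of $I_{i-1}$, replacing each edge $e$ by the route through $m_{e,y}$. This serves the copy and visits every vertex associated with $y$ during its slot. Each item is used in exactly one slot. ∎

Consider online algorithms on $G_i$ that meet all deadlines, with their moves expanded into walks along edges. Let $A_i$ be the infimum of the expected distance traveled between serving the first and last requests of $I_i$. Independent random information cannot lower this infimum.

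**Lemma 14.** $A_i\ge TA_{i-1}+TW_{i-1}/32$.

*Proof.* Cut the algorithm's walk at the visits to $p$ that serve the first and last requests of each copy of $I_{i-1}$. This produces $T$ *slot pieces* and some remaining pieces. All are closed walks at $p$.

Project each slot piece to $G_{i-1}$. Replace a passage through $m_{e,y}$ by the edge $e$, and delete an excursion to $m_{e,y}$ that returns to the same end of $e$. Each operation saves at least $\ell(e)/L$.

The projection can be carried out online, by waiting at the last old vertex visited, and it serves the copy. The copy is independent of the game and of the earlier copies. So each projected piece has expected length at least $A_{i-1}$.

In the remaining pieces, every visit to $m_{e,y}$ costs at least $\ell(e)$. The walk's length therefore exceeds the total projected length by at least $\sum_e\ell(e)C_e$, where $C_e$ is the price, in the game, of the visits to the vertices $m_{e,y}$.

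For each fixed $e$, these visits form an online strategy for the game. Lemma 12(b) gives $\mathbb E[C_e]\ge T/32$. Summing over the edges of stage $i-1$ proves the lemma. ∎

*Proof of Theorem 2.* Since $W_{i-1}\ge T^{i-1}$, Lemma 14 gives $A_L\ge LT^L/32$. By Lemma 13, every outcome of $I_L$ has optimal cost at most $2W_L<6T^L$. Averaging over the input distribution shows that every randomized algorithm has ratio at least $L/192$. Concatenating independent copies of $I_L$ makes any additive constant negligible.

The graph $G_L$ has at most $2+(2T)^L=2^{O(L^2)}$ vertices. Given $n$, choose the largest $L$ for which it has at most $n$ vertices, and pad it by subdividing edges. Subdivision does not change distances between request locations, so it does not help the algorithm. Then $L=\Omega(\sqrt{\log n})$. ∎
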